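\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\stsyscat}{cat_{stsys}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\stsys}{stsys}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Stable Systolic Category and the Cup-length]{Stable Systolic Category Equals the Rational Cup-length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dranishnikov and Rudyak proved that $\stsyscat M=\cl_\Q M$ for simply connected closed manifolds of dimension $\le 7$. We give a short proof that uses no rational homotopy theory and no analysis of partitions. It establishes the equality for all closed connected orientable manifolds.
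\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Throughout, $M$ is a closed connected oriented smooth manifold of dimension $n\ge1$. The stable systolic category $\stsyscat M$ of Katz and Rudyak \cite{KR} counts how many stable systoles can be multiplied together in a lower bound for the volume that is valid for all metrics on $M$. The basic source of such bounds is the following result, \cite[7.4.C]{Gr}; see also \cite{BK}.

\begin{thm}[Gromov]\label{t:gromov}
Let $x_i\in H^{k_i}(M;\Q)$, $i=1,\dots,d$, be classes of positive degrees whose product is a nonzero element of $H^n(M;\Q)$. Then, for some constant $C$, all Riemannian metrics $g$ on $M$ satisfy
\begin{equation}\label{eq:main}
\stsys_{k_1}(M,g)\cdots\stsys_{k_d}(M,g)\le C\vol(M,g).
\end{equation}
\end{thm}

The rational cup-length $\cl_\Q M$ is the largest number of rational classes of positive degree with nonzero product. By Poincar\'e duality a longest such product has degree $n$, so $\stsyscat M\ge\cl_\Q M$. Dranishnikov and Rudyak proved that equality holds for simply connected manifolds of dimension $\le7$, \cite[Theorem 4.6]{DR}. Before that, Babenko \cite{Ba} and Brunnbauer \cite{Br} had proved the converse of Theorem~\ref{t:gromov} for equal degrees $k_i$. Later Ryu \cite{Ry} obtained the equality for products of real homology spheres. The authors of \cite{DR} expected the equality to fail in general, and the question is listed as open in \cite{Ry}.

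We prove the theorem of Dranishnikov and Rudyak by a simpler argument, which needs neither of its restrictions.

\begin{thm}\label{t:main}
For every closed connected orientable manifold $M$ we have $\stsyscat M=\cl_\Q M$.
\end{thm}

\medskip
Let us fix the terminology. Metrics are smooth, and (co)homology is integral unless coefficients are shown. The volume of a smooth real chain $\sum r_i\sigma_i$ is $\sum|r_i|\vol\sigma_i$. The \emph{stable $k$-systole} $\stsys_k(M,g)$ is the infimum of the volumes of smooth real $k$-cycles that represent nonzero elements in the image of $H_k(M)\to H_k(M;\R)$. It is infinite if the Betti number $b_k(M)$ vanishes.

\begin{defin}
A partition $n=k_1+\dots+k_d$ into positive integers is \emph{stable categorical} for $M$ if \eqref{eq:main} holds with a constant independent of $g$. The greatest $d$ for which such a partition exists is denoted by $\stsyscat M$.
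\end{defin}

The proof in \cite{DR}, like the one in \cite{Br}, maps $M$ to a product of odd-dimensional spheres and their loop spaces. The existence of this map rests on Serre's finiteness theorem and rationalization, and its use rests on the cell structure and the cohomology ring of the loop spaces. The map is then pushed into the $(n-1)$-skeleton. This is possible under arithmetic conditions on the partition, which are checked case by case.

We instead take the map $u_N$ that classifies $N$ times a basis of the cohomology of $M$, and let $N$ grow. Pulling back a fixed metric by $u_N$ makes all stable systoles at least $N$. On the other hand, by inclusion--exclusion, $(u_N)_*[M]$ is a polynomial in $N$ whose degree, modulo torsion, is at most $c=\cl_\Q M$. Hence $u_N$ can be deformed to have volume $O(N^c)$, and this rules out all partitions with more than $c$ parts at once. We never need to know the homology of the target. From the earlier proofs we keep two devices: Hopf's cancellation of preimages and Babenko's pull-back of metrics.

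Section~\ref{s:deform} contains the cancellation argument, and Section~\ref{s:prelim} the polynomial formula. In Section~\ref{s:cup} we construct the metrics and prove Theorem~\ref{t:main}.

\section{Deformations of maps onto cycles}\label{s:deform}

As in \cite{DR}, a map is called \emph{$\pi$-surjective} if it is onto on fundamental groups. The next lemma is a known form of the Hopf trick, cf.\ \cite{Ep,Wh,Ba,Br}. We derive it from the relative Hurewicz theorem \cite[Theorem 4.37]{Ha}: if $(X,A)$ is an $(n-1)$-connected pair of path connected spaces and $n\ge3$, then $\pi_n(X,A)\to H_n(X,A)$ is onto, and its kernel is generated by the elements $\gamma v-v$ with $\gamma\in\pi_1(A)$ and $v\in\pi_n(X,A)$.

\begin{lem}\label{l:hopf}
Let $n\ge3$, and let $f:M\to X$ be a $\pi$-surjective map to a connected smoothly triangulated manifold, possibly noncompact. Let $z=\sigma_1+\dots+\sigma_t$ be a simplicial cycle representing $f_*[M]$, where the oriented simplices $\sigma_i$ may repeat. Then $f$ is homotopic to a PL map that sends $t$ disjoint $n$-simplices isomorphically onto $\sigma_1,\dots,\sigma_t$ and sends the rest of $M$ into the $(n-1)$-skeleton $A$ of $X$.
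\end{lem}

\begin{proof}
Triangulate $M$ smoothly and make $f$ cellular. The restriction of $f$ to each $n$-simplex, oriented as $M$, gives a class in $\pi_n(X,A)$. The Hurewicz images of these classes add up to $[z]\in H_n(X,A)$.

Let two $n$-simplices share an $(n-1)$-face $\rho$. Any $v\in\pi_n(X,A)$ is represented by a homotopy $\rho\times[0,1]\to X$ rel $\partial\rho$ that starts at $f|_\rho$ and ends in $A$. Extend it to a homotopy of $f$ supported in the two simplices. This subtracts $v$ from the class of one of them and adds $v$ to the class of the other. Thus we can carry any summand along any chain of adjacent $n$-simplices.

Carry all the classes into one simplex $\tau$. Next, note that carrying $v$ around a closed chain replaces it by $\gamma v$, where $\gamma\in\pi_1(X)=\pi_1(A)$ is the image of the corresponding loop in $M$. Since $f$ is $\pi$-surjective, we can add any element $\gamma v-v$ to the class of $\tau$. So, by the Hurewicz theorem, we can make this class equal to the sum of the classes of $\sigma_1,\dots,\sigma_t$, joined to the base point by paths in $A$. All other $n$-simplices have class zero.

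Now deform $f$ on each $n$-simplex rel boundary. The simplices other than $\tau$ can be pushed into $A$. On $\tau$ we can arrange that $t$ small disjoint simplices go isomorphically onto the $\sigma_i$ and the remainder goes into $A$. Finally, relative simplicial approximation \cite{Ze}, with target $A$, makes the map PL outside the small simplices as well.
\end{proof}

\begin{cor}\label{c:metric}
In the situation of Lemma~\ref{l:hopf}, let $g_X$ be a Riemannian metric on $X$. Then there are a metric $g$ on $M$ with $\vol(M,g)<\vol z+1$ and a smooth $1$-Lipschitz map $h:(M,g)\to(X,g_X)$ homotopic to $f$.
\end{cor}

\begin{proof}
The PL map $h_0$ of Lemma~\ref{l:hopf} is Lipschitz, and $\vol(M,h_0^*g_X)=\sum\vol\sigma_i=\vol z$. Mollification gives smooth maps that converge uniformly to $h_0$, with uniformly bounded differentials converging almost everywhere. By dominated convergence, one of them, $h$, is homotopic to $h_0$ and has $\vol(M,h^*g_X)<\vol z+1$. Following \cite{Ba}, put $g=h^*g_X+\delta g_0$, where $g_0$ is any metric on $M$ and $\delta>0$ is small.
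\end{proof}

\section{Preliminary results on multiples of cohomology classes}\label{s:prelim}

Choose classes $a_i\in H^{r_i}(M)$, $r_i\ge2$, $i=1,\dots,m$, that give a basis of $H^k(M)/\mathrm{torsion}$ for every $k\ge2$. Put $K=\prod_iK(\Z,r_i)$. Homotopy classes of maps from a CW complex $Y$ to $K$ correspond to elements of $\prod_iH^{r_i}(Y)$. For an integer $N\ge0$, let
\[
u_N:M\to K
\]
be the map that corresponds to $(Na_1,\dots,Na_m)$.

The alternating sums in the next proof are the modified diagonals of Gross and Schoen \cite{GS}, which are related to multiplication by $N$ on abelian varieties in \cite{MY}. In topology they go back to the reduced diagonal of Berstein and Hilton \cite{BH}.

\begin{lem}\label{l:poly}
Let $y\in H_s(M)$ and $p\in\Z$. Suppose that $y$ is annihilated by all products of more than $p$ rational classes of positive degree (for $p<0$ this includes the empty product $1$). Then there are classes $w_\ell\in H_s(K)$ and an integer $q>0$ such that
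\[
(u_N)_*y=\sum_{0\le\ell\le p}\binom N\ell w_\ell
\]
for all $N$ divisible by $q$.
\end{lem}

\begin{proof}
Up to homotopy we may regard $M$ as a finite CW complex with a single vertex $*$. Let $e:M\to M$ be the constant map to $*$. For $\ell\ge0$ and $S\subset\{1,\dots,\ell\}$, let $\Delta_S:M\to M^\ell$ be the map whose $j$-th coordinate is the identity if $j\in S$, and is $e$ otherwise. Put
\[
\Gamma_\ell=\sum_S(-1)^{\ell-|S|}(\Delta_S)_*y\in H_s(M^\ell).
\]
On cellular chains, $\Gamma_\ell$ is obtained by applying $(1-e_\#)^{\otimes\ell}$ to the image of $y$ under the diagonal. This operator kills every product cell that has $*$ as a factor. Hence $\Gamma_\ell=0$ for $\ell>s$. Furthermore, for homogeneous $x_j\in H^*(M;\Q)$ we have
\[
\la x_1\times\dots\times x_\ell,\Gamma_\ell\ra
=\la(x_1-e^*x_1)\cup\dots\cup(x_\ell-e^*x_\ell),y\ra .
\]
Each factor on the right is zero or has positive degree. So, by the K\"unneth formula, $\Gamma_\ell$ is a torsion class for $\ell>p$. In particular, if $p<0$ then $\Gamma_0\in H_s(\mathrm{pt})$ is zero.

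Let $\mu:M^\ell\to K$ correspond to the classes $\sum_j\mathrm{pr}_j^*a_i$, $i=1,\dots,m$. Then $\mu\Delta_S\simeq u_{|S|}$, and therefore
\[
w_\ell:=\mu_*\Gamma_\ell=\sum_{r=0}^\ell(-1)^{\ell-r}\binom\ell r(u_r)_*y .
\]
Binomial inversion gives $(u_N)_*y=\sum_{\ell=0}^s\binom N\ell w_\ell$. For $\ell\ge1$ we have $\binom N\ell=\frac N\ell\binom{N-1}{\ell-1}$, so the torsion terms with $\ell>p$ vanish once $N$ is divisible by $s!$ times the product of their orders.
\end{proof}

We want the target of $u_N$ to be a manifold. Take $K$ to be a countable CW complex. Its $(n+1)$-skeleton is homotopy equivalent to a countable simplicial complex of finite dimension \cite[Theorem 2C.5]{Ha}. Passing to the mapping telescope of finite subcomplexes, and then to a regular neighborhood of a proper embedding, we obtain a homotopy equivalent open subset $U$ of a Euclidean space. It is simply connected, and $H_s(U)=H_s(K)$ for $s\le n$. From now on we regard $u_N$ as a map to $U$, and the $w_\ell$ as classes in $U$.

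Represent the fundamental classes of the factors $K(\Z,r_i)$ by closed forms $\omega_i$ on $U$, so that $u_N^*[\omega_i]=Na_i$ in real cohomology. Fix a metric $g_U$ on $U$ so large that every $\omega_i$ has comass $\le1$, that is, has absolute value $\le1$ on orthonormal frames. A sufficiently large function times the Euclidean metric will do. None of these choices depends on $N$.

\begin{lem}\label{l:sys}
Suppose that $N$ times a basis of $H^k(M)/\mathrm{torsion}$ is represented by closed forms of comass $\le1$ on $(M,g)$. Then $\stsys_k(M,g)\ge N$.
\end{lem}

\begin{proof}
Let a real cycle $\zeta$ represent a nonzero class in the image of $H_k(M)$. Some element of the basis takes a nonzero integer value on it. For the corresponding form $\omega$ we get $N\le|\int_\zeta\omega|\le\vol\zeta$.
\end{proof}

\section{The cup-length and the growth of volume}\label{s:cup}

\begin{thm}\label{t:metrics}
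Let $n\ge3$ and $c=\cl_\Q M$. There is a constant $C$ such that, for arbitrarily large $N$, the manifold $M$ carries a metric $g_N$ with
\[
\vol(M,g_N)\le CN^c\qquad\text{and}\qquad\stsys_k(M,g_N)\ge N\quad\text{for all }k\ge1 .
\]
\end{thm}

\begin{proof}
Assume first that $b_1(M)=0$; this case already covers all simply connected manifolds. Apply Lemma~\ref{l:poly} with $y=[M]$ and $p=c$. Triangulate $U$ and represent each $w_\ell$ by a simplicial cycle $z_\ell$. If $q$ divides $N$, then $(u_N)_*[M]$ is represented by the cycle $\sum_{\ell\le c}\binom N\ell z_\ell$, which has volume $O(N^c)$. Since $U$ is simply connected, Corollary~\ref{c:metric} gives a metric $g_N$ of volume $O(N^c)$ and a smooth $1$-Lipschitz map $h\simeq u_N$. The forms $h^*\omega_i$ have comass $\le1$ and represent the classes $Na_i$. Now Lemma~\ref{l:sys} gives $\stsys_k(M,g_N)\ge N$.

\medskip
Now let $b=b_1(M)>0$. Multiplying the classes of degree one by $N$ would destroy $\pi$-surjectivity, so we stretch their target instead. Let $T=\R^b/\Z^b$, with coordinates $\theta_i$, and choose $j:M\to T$ such that the classes $j^*[d\theta_i]$ form a basis of $H^1(M)$. Then $j$ is $\pi$-surjective, and hence so is
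\[
f_N=(j,u_N):M\to T\times U .
\]
Give $T\times U$ the metric $G_N=N^2\sum d\theta_i^2+g_U$. The forms $N\,d\theta_i$ and $\omega_i$ have comass $\le1$ in this metric. In each degree, their pull-backs under $f_N$ represent $N$ times a basis modulo torsion. So, by Corollary~\ref{c:metric} and Lemma~\ref{l:sys}, it again suffices to represent $(f_N)_*[M]$ by a simplicial cycle of volume $O(N^c)$.

For $I\subset\{1,\dots,b\}$, let $T_I\subset T$ be the coordinate subtorus, and let $\xi_I\in H^{|I|}(M)$ be the product of the classes $j^*[d\theta_i]$, $i\in I$. As $H_*(T)$ is free, the K\"unneth formula gives
\[
(j,\mathrm{id})_*[M]=\sum_I[T_I]\times y_I,\qquad y_I\in H_{n-|I|}(M),
\]
where $\la x,y_I\ra=\pm\la\xi_I\cup x,[M]\ra$ for $x\in H^{n-|I|}(M;\Q)$. Thus Lemma~\ref{l:poly} applies to $y_I$ with $p=c-|I|$. For all sufficiently divisible $N$ we obtain
\[
(f_N)_*[M]=\sum_I\ \sum_{0\le\ell\le c-|I|}\binom N\ell\,[T_I]\times w_{I,\ell},
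\]
with classes $w_{I,\ell}$ independent of $N$. Triangulate $T\times U$ so that each $T_I\times U$ is a subcomplex, and represent $[T_I]\times w_{I,\ell}$ by a fixed simplicial cycle in $T_I\times U$. Passing from $G_1$ to $G_N$ multiplies the volume of this cycle by at most $N^{|I|}$. Therefore each term of the sum contributes volume $O(N^{\ell+|I|})=O(N^c)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Theorem~\ref{t:gromov}, we only have to show that $d\le c=\cl_\Q M$ for every stable categorical partition with $d$ parts. If $n\ge3$, substitute the metrics $g_N$ into \eqref{eq:main}. We get $N^d=O(N^c)$ for arbitrarily large $N$, so $d\le c$. If $n\le2$, then either $c=n\ge d$, or $M=S^2$, where $b_1=0$ forces $d=1=c$.
\end{proof}

A simply connected manifold is orientable, so we recover the main theorem of \cite{DR}.

\begin{cor}[Dranishnikov--Rudyak]
If $M$ is a simply connected closed manifold of dimension $\le7$, then $\stsyscat M=\cl_\Q M$.
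\end{cor}

Theorem~\ref{t:main} also contains Theorems 4.1, 4.7 and 4.8 of \cite{DR}, with no condition on the partition, and the orientable case of their Theorem 4.9. Since the cup-length is a lower bound for the Lusternik--Schnirelmann category, we have the following consequence in all dimensions.

\begin{cor}
The stable systolic category of a closed connected orientable manifold does not exceed its Lusternik--Schnirelmann category.
\end{cor}

\begin{rem}
It is asked in \cite[Remark 4.10]{DR} whether a stable categorical partition with $\cl_\Q M$ parts must come from a nonzero product of classes of the same degrees. It need not. The manifold
\[
M=(S^3)^4\,\#\,(S^2\times S^2\times S^4\times S^4)
\]
has $\cl_\Q M=4$. By Theorem~\ref{t:gromov}, the partitions $(3,3,3,3)$ and $(2,2,4,4)$ are stable categorical. The geometric mean of the two inequalities shows that $(2,3,3,4)$ is stable categorical too. But $H^5(M;\Q)=0$, so every product of classes of degrees $2,3,3,4$ vanishes.
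\end{rem}

\begin{thebibliography}{MY}

\bibitem[Ba]{Ba} I.~K. Babenko, \emph{Asymptotic invariants of smooth manifolds}, Russian Acad. Sci. Izv. Math. \textbf{41} (1993), 1--38.

\bibitem[BK]{BK} V. Bangert and M. Katz, \emph{Stable systolic inequalities and cohomology products}, Comm. Pure Appl. Math. \textbf{56} (2003), 979--997.

\bibitem[BH]{BH} I. Berstein and P.~J. Hilton, \emph{Category and generalized Hopf invariants}, Illinois J. Math. \textbf{4} (1960), 437--451.

\bibitem[Br]{Br} M. Brunnbauer, \emph{On manifolds satisfying stable systolic inequalities}, Math. Ann. \textbf{342} (2008), 951--968.

\bibitem[DR]{DR} A.~N. Dranishnikov and Yu.~B. Rudyak, \emph{Stable systolic category of manifolds and the cup-length}, J. Fixed Point Theory Appl. \textbf{6} (2009), 165--177. Statement numbers refer to arXiv:0812.4637.

\bibitem[Ep]{Ep} D.~B.~A. Epstein, \emph{The degree of a map}, Proc. London Math. Soc. (3) \textbf{16} (1966), 369--383.

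\bibitem[Gr]{Gr} M. Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. \textbf{18} (1983), 1--147.

\bibitem[GS]{GS} B.~H. Gross and C. Schoen, \emph{The modified diagonal cycle on the triple product of a pointed curve}, Ann. Inst. Fourier \textbf{45} (1995), 649--679.

\bibitem[Ha]{Ha} A. Hatcher, \emph{Algebraic Topology}, Cambridge University Press, 2002.

\bibitem[KR]{KR} M.~G. Katz and Yu.~B. Rudyak, \emph{Lusternik--Schnirelmann category and systolic category of low-dimensional manifolds}, Comm. Pure Appl. Math. \textbf{59} (2006), 1433--1456.

\bibitem[MY]{MY} B. Moonen and Q. Yin, \emph{On a question of O'Grady about modified diagonals}, arXiv:1311.1185.

\bibitem[Ry]{Ry} H. Ryu, \emph{Stable systolic category of the product of spheres}, Algebr. Geom. Topol. \textbf{11} (2011), 983--999.

\bibitem[Wh]{Wh} B. White, \emph{Mappings that minimize area in their homotopy classes}, J. Differential Geom. \textbf{20} (1984), 433--446.

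\bibitem[Ze]{Ze} E.~C. Zeeman, \emph{Relative simplicial approximation}, Proc. Cambridge Philos. Soc. \textbf{60} (1964), 39--43.

\end{thebibliography}

\end{document}
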